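# Every hyponormal operator has a nontrivial invariant subspace

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every hyponormal operator on a complex Hilbert space of dimension at least two has a nontrivial closed invariant subspace, with no assumption on its spectrum. The same holds for every operator $T$ such that the positive and negative parts of $T^*T-TT^*$ have different traces. If $T^*T-TT^*$ is of trace class and the principal function of $T$ is not zero, then $T$ has a nontrivial hyperinvariant subspace.

## 1. Introduction

Operators are bounded and subspaces are closed. A subspace is *rationally invariant* for $T$ if it is invariant under $r(T)$ for every rational function $r$ with poles off $\sigma(T)$. It is *hyperinvariant* if it is invariant under the commutant $\{T\}'$.

Bracci and Gallardo-Gutiérrez [6] describe the invariant subspaces of finite index shifts by determinants. They deduce that a contraction has a nontrivial invariant subspace if its defect $1-T^*T$ has finite rank. Recent preprints answer the general invariant and hyperinvariant subspace problems in the negative. The first counterexample is due to Claude (Anthropic) and is reproduced in [10]; the second is due to OpenAI [15]. The question is therefore which natural conditions force invariant subspaces to exist.

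We study the defect from normality,
$$D=[T^*,T]=T^*T-TT^*.$$
The operator $T$ is *hyponormal* if $D\ge0$. The main known results are as follows.

- S. Brown [7] proved in 1978 that subnormal operators have nontrivial invariant subspaces. Thomson [19] gave a short proof that yields rationally invariant subspaces.
- Berger and Shaw [5] proved that a rationally cyclic hyponormal operator has trace-class self-commutator. Berger [4] proved that sufficiently high powers of a hyponormal operator have nontrivial invariant subspaces.
- Using Putinar's model [17], Brown [8] proved in 1987 that a hyponormal operator has a nontrivial invariant subspace if its spectrum is thick, for instance if $R(\sigma(T))\ne C(\sigma(T))$. Müller and Tomilov [14] gave another spectral criterion in 2026, and record the general hyponormal case as open.
- Guo, Jiang, Wang and Zhu [11] recently proved that trace-class perturbations of subnormal operators have nontrivial invariant subspaces. See [13] for an extension.

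We settle the hyponormal case.

**Theorem A.** *Every hyponormal operator on a complex Hilbert space of dimension at least two has a nontrivial rationally invariant subspace.*

From now on $H$ is a separable infinite-dimensional complex Hilbert space. The next two results do not assume $D\geq 0$.

**Theorem B.** *Let $T\in B(H)$ have trace-class self-commutator. Suppose that $\operatorname{tr}[T^{*m},T^n]\neq0$ for some $m,n\ge1$. Then $T$ has a nontrivial hyperinvariant subspace.*

By the trace formula of Helton–Howe and Carey–Pincus [12, 9], the second hypothesis says that the principal function of $T$ does not vanish almost everywhere. We do not use that theory.

**Theorem C.** *Let $T\in B(H)$, and let $D_+$ and $D_-$ be the positive and negative parts of $[T^*,T]$. If $\operatorname{tr}D_+\ne\operatorname{tr}D_-$ in $[0,\infty]$, then $T$ has a nontrivial rationally invariant subspace.*

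**Corollary D.** *The following operators on $H$ have nontrivial invariant subspaces:*

1. *every $S+K$ with $S$ hyponormal and $K$ of trace class;*
2. *every $p$-hyponormal operator, that is, every $T$ with $(T^*T)^p\ge(TT^*)^p$, where $0<p<1$.*

In (1), the case of normal $S$ is quoted from [11]. Nothing else in this paper depends on [11]. We do not settle the hyperinvariant subspace problem for hyponormal operators whose self-commutator is not of trace class.

### Method

The proof has two independent halves, joined by the following notion. We write $d\lambda$ for area measure and $|E|$ for the area of $E\subset\mathbb C$.

**Definition.** A *model* for a unital algebra $\mathcal A\subset B(H)$ is a bounded linear map $X:H\to L^q(\Lambda;\mathbb C^k)$, where $\Lambda\subset\mathbb C$, $0<|\Lambda|<\infty$, $k\ge 1$ and $2<q<\infty$, with these properties.

- **(M1)** $X$ is compact as an operator into $L^2(\Lambda;\mathbb C^k)$.
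- **(M2)** There is a sequence $(x_j)$ in $H$ such that the vectors $(Xx_j)(\lambda)$ span $\mathbb C^k$ for a.e. $\lambda\in\Lambda$.
- **(M3)** For each $S\in\mathcal A$ there is a measurable $\Phi_S:\Lambda\to M_k(\mathbb C)$ such that, for every $x\in H$, $XSx=\Phi_S\,Xx$ a.e.

**Theorem E.** *If $[T^*,T]$ is of trace class and has positive trace, then $\{T\}'$ has a model.*

**Theorem F.** *A unital algebra that has a model has a nontrivial invariant subspace.*

For Theorem E (Sections 2–4) we show that certain logarithmic determinants built from $((T-\lambda)(T-\lambda)^*+|w|^2)^{-1}$ are superharmonic in $(\lambda,w)\in\mathbb C^2$. The trace of $D$ forces Riesz mass onto the plane $w=0$. This gives power growth as $w\to0$, and the directions of growth define $X$.

For Theorem F (Section 5) we repeatedly concentrate a function $g$ on a random sparse set, and correct a vector $x$ so that $Xx$ becomes smaller on that set.

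Several ideas have well-known ancestors. The identities of Section 3 are modelled on the ADHM construction [3]. The convergence of projections in Section 4 is the standard argument from the multiplicative ergodic theorem [18]. The sampling is a form of Maurey's empirical method [16]. Successive correction of a pair of vectors is Brown's idea [7], and an exponent larger than $2$ is also decisive in [19].

## 2. Potentials on $\mathbb C^2$

Write $z=(\lambda,w)\in\mathbb C^2=\mathbb R^4$, $\varepsilon=|w|^2$ and $Z=\{w=0\}$. A continuous function $u:\mathbb C\times(0,\infty)\to[0,\infty)$ is a *potential of mass $m$*, where $0\le m<\infty$, if $z\mapsto u(\lambda,|w|^2)$ is superharmonic on $\mathbb C^2\setminus Z$ and $|z|^2u\to m$ as $|z|\to\infty$.

The closed set $Z$ is polar, so such a function extends to a nonnegative superharmonic function on $\mathbb R^4$. The Riesz decomposition theorem and the decay at infinity give a positive measure $\nu$ with
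$$u(\lambda,|w|^2)=\int\frac{d\nu(z')}{|z-z'|^2}\qquad(w\ne0).\tag{2.1}$$
See [2, Chapters 4 and 5] for these two classical facts. Off $Z$ we have $\nu=-\Delta u/4\pi^2$. The mean of $|z-z'|^{-2}$ over the sphere $|z|=R$ is $\max(R,|z'|)^{-2}$. Multiplying by $R^2$ and letting $R\to\infty$ shows that $\nu(\mathbb C^2)=m$.

**Lemma 2.1.** *Let $u$ be a potential of mass $m$ with measure $\nu$, and let $\Omega\subset\mathbb C$ be an open disc of radius $R$.*

(a) $\displaystyle\int_\Omega u(\lambda,\varepsilon)\,d\lambda\le 2\pi m\operatorname{arsinh}(R/\sqrt\varepsilon)=m\big(\pi\log(1/\varepsilon)+O_R(1)\big)$ *for $0<\varepsilon<1$.*

(b) $\displaystyle\liminf_{\varepsilon\to0}\frac1{\log(1/\varepsilon)}\int_\Omega u(\lambda,\varepsilon)\,d\lambda\ge\pi\,\nu(\Omega\times\{0\})$.

(c) *For a.e. $\lambda$, the ratio $u(\lambda,\varepsilon)/\log(1/\varepsilon)$ has a finite limit as $\varepsilon\to0$.*

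*Proof.* Average (2.1) over the argument of $w$. With $z'=(\lambda',w')$ and $d=|\lambda-\lambda'|$, this gives $u(\lambda,\varepsilon)=\int K\,d\nu$, where
$$K=\Big[\big(d^2+(\sqrt\varepsilon-|w'|)^2\big)\big(d^2+(\sqrt\varepsilon+|w'|)^2\big)\Big]^{-1/2}\le k^+_\varepsilon(d):=\frac1{d\sqrt{d^2+\varepsilon}}.$$
When $w'=0$ we have $K=k^-_\varepsilon(d):=(d^2+\varepsilon)^{-1}$.

Both kernels $k_\varepsilon^\pm$ decrease in $d$. For each $r>0$ they are bounded on $d\ge r$ uniformly in $\varepsilon$, and their integrals over $d<r$ equal $\pi\log(1/\varepsilon)+O_r(1)$.

The integral of $k^+_\varepsilon$ over $\Omega$ is at most its integral over $d<R$, which is $2\pi\operatorname{arsinh}(R/\sqrt\varepsilon)$. This proves (a). For (b), keep only the part of $\nu$ on $\Omega\times\{0\}$ and apply Fatou's lemma.

For (c), let $\mu$ be a finite positive measure on $\mathbb C$. Its symmetric derivative $\mu'(\lambda)$ with respect to area exists and is finite a.e. At such a point,
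$$\frac1{\log(1/\varepsilon)}\int k^\pm_\varepsilon(|\lambda-\lambda'|)\,d\mu(\lambda')\longrightarrow\pi\mu'(\lambda).$$
Indeed, $k_\varepsilon^\pm1_{\{d<r\}}$ is a positive mixture of indicators of discs centred at $\lambda$ of radius at most $r$, and $r$ can be taken arbitrarily small.

Let $\nu_0$ and $\nu_\tau$ be the projections to the $\lambda$-plane of the restrictions of $\nu$ to $Z$ and to $\{0<|w'|<\tau\}$. On $|w'|\ge\tau$ the kernel $K$ stays uniformly bounded as $\varepsilon\to0$. So for a.e. $\lambda$, all limit points of the ratio in (c) lie between $\pi\nu_0'(\lambda)$ and $\pi\nu_0'(\lambda)+\pi\nu_\tau'(\lambda)$. Since $\int\nu_\tau'\,d\lambda\le\nu_\tau(\mathbb C)\to0$ as $\tau\to0$, (c) follows. ∎

## 3. Superharmonic determinants and growth exponents

In Sections 3 and 4, $D$ is of trace class and $\operatorname{tr}D>0$. The operators $\xi=D_+^{1/2}$ and $\zeta=D_-^{1/2}$ are Hilbert–Schmidt. Put $t=T-\lambda$, so that $t^*t-tt^*=\xi^2-\zeta^2$. For $\varepsilon=|w|^2>0$ define
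$$A=(tt^*+\varepsilon)^{-1},\qquad B=(t^*t+\varepsilon)^{-1},$$
$$F=(tt^*+\xi^2+\varepsilon)^{-1}=(t^*t+\zeta^2+\varepsilon)^{-1},\qquad G=1+\xi A\xi .$$
Let $\mu_j=1+s_j(\xi A\xi)$, where $s_1\ge s_2\ge\cdots$ denote singular values. Put
$$W=\log\det G,\qquad W'=\log\det(1+\zeta B\zeta),\qquad V_k=\sum_{j\le k}\log\mu_j .$$

**Lemma 3.1.**

(a) *For $x\in H$, the function $\langle Fx,x\rangle$ is a potential of mass $\|x\|^2$.*

(b) *$W$ and $W'$ are potentials of masses $\operatorname{tr}D_+$ and $\operatorname{tr}D_-$, and $\Delta W=\Delta W'$ off $Z$.*

(c) *$W-V_k$ is a potential of mass $\sum_{j>k}s_j(D_+)$.*

*Proof.* All these functions are continuous and nonnegative. For $R\in\{A,B,F\}$ we have $|z|^2R\to1$ in norm as $|z|\to\infty$. Hence $|z|^2\xi A\xi\to D_+$ and $|z|^2\zeta B\zeta\to D_-$ in trace norm, which gives the stated masses. It remains to compute Laplacians.

Let $\mathcal L=\partial_\lambda\partial_{\bar\lambda}+\partial_w\partial_{\bar w}=\Delta/4$. Each $R\in\{A,B,F\}$ has the form $(tt^*+C+|w|^2)^{-1}$ with $C$ constant. Therefore
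$$\partial_\lambda R=Rt^*R,\quad\partial_{\bar\lambda}R=RtR,\quad\partial_wR=-\bar wR^2,\quad\partial_{\bar w}R=-wR^2,\tag{3.1}$$
and
$$\mathcal LR=R\,(tRt^*+t^*Rt+2\varepsilon R-2)\,R .$$
The identities $t^*At=1-\varepsilon B$ and $tBt^*=1-\varepsilon A$ give $2=tBt^*+t^*At+\varepsilon(A+B)$. Put $Y=A-F\ge0$ and $Y'=B-F\ge0$. Substituting, we obtain
$$\begin{aligned}
\mathcal LF&=-F\big(tY't^*+t^*Yt+\varepsilon(Y+Y')\big)F,\\
\mathcal LA&=A\big(t(Y-Y')t^*+\varepsilon(Y-Y')\big)A,\\
\mathcal LB&=B\big(t^*(Y'-Y)t+\varepsilon(Y'-Y)\big)B .
\end{aligned}\tag{3.2}$$
The first line proves (a).

For trace-class operators $Y_1,Y_2$ put
$$Q(Y_1,Y_2)=\operatorname{tr}(Y_1tY_2t^*)+\varepsilon\operatorname{tr}(Y_1Y_2).$$
This is bilinear, and is nonnegative when $Y_1,Y_2\ge0$. For a Hilbert–Schmidt operator $c$ put $G_c=1+c^*Ac$, $W_c=\log\det G_c$, and
$$Y_c=AcG_c^{-1}c^*A=A-(tt^*+cc^*+\varepsilon)^{-1}.\tag{3.3}$$
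The last equality is the Woodbury identity. The function $c^*Ac$ is smooth in trace norm off $Z$, and in each complex variable
$$\partial\bar\partial W_c=\operatorname{tr}(G_c^{-1}\partial\bar\partial G_c)-\operatorname{tr}(G_c^{-1}\,\bar\partial G_c\,G_c^{-1}\,\partial G_c).$$
Sum over the two variables. By (3.2) and cyclicity of the trace, the first traces add up to $Q(Y_c,Y-Y')$. By (3.1), the second traces add up to $Q(Y_c,Y_c)$. Thus
$$\mathcal LW_c=Q(Y_c,\,Y-Y_c-Y').\tag{3.4}$$

For $c=\xi$ we have $Y_c=Y$, so $\mathcal LW=-Q(Y,Y')\le0$. Since $Y'=B\zeta(1+\zeta B\zeta)^{-1}\zeta B$, the same computation with the third line of (3.2) gives
$$\mathcal LW'=\operatorname{tr}\big(Y't^*(Y'-Y)t\big)+\varepsilon\operatorname{tr}\big(Y'(Y'-Y)\big)-Q(Y',Y')=-Q(Y,Y').$$
This proves (b).

Now let $c=\xi P$, where $P$ is an orthogonal projection of rank $k$. Then $cc^*\le\xi^2$, so $0\le Y_c\le Y$ by (3.3). By (3.4),
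$$\mathcal L(W-W_{\xi P})=-Q(Y-Y_c,Y')-Q(Y_c,Y-Y_c)\le0 .$$
By the min–max principle, $V_k=\max_PW_{\xi P}$. Hence the continuous function $W-V_k$ is an infimum of superharmonic functions. It satisfies the super-mean-value inequality, which proves (c). ∎

Put $\varepsilon_n=e^{-n}$.

**Proposition 3.2.** *There are a bounded Borel set $\Lambda$ with $|\Lambda|>0$, integers $k,n_0\ge1$, and numbers $\alpha>\beta>0$ such that*
$$\mu_k(\lambda,\varepsilon_n)\ge e^{\alpha n},\qquad\mu_{k+1}(\lambda,\varepsilon_n)\le e^{\beta n}\qquad(\lambda\in\Lambda,\ n\ge n_0).\tag{3.5}$$

*Proof.* Apply Lemma 2.1(c) to $W$ and to every $W-V_j$. For a.e. $\lambda$, all the limits
$$\gamma_j(\lambda)=\lim_{\varepsilon\to0}\frac{\log\mu_j(\lambda,\varepsilon)}{\log(1/\varepsilon)}$$
exist, and $\gamma_1\ge\gamma_2\ge\dots\ge0$. Also $\sum_j\gamma_j<\infty$ a.e., because $V_j\le W$.

Let $\nu_W$ and $\nu_{W'}$ be the measures of $W$ and $W'$. They agree off $Z$, so
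$$\nu_W(Z)-\nu_{W'}(Z)=\operatorname{tr}D_+-\operatorname{tr}D_->0.$$
Choose an open disc $\Omega$ with $\nu_W(\Omega\times\{0\})>0$. Then choose $l$ with $\sum_{j>l}s_j(D_+)<\nu_W(\Omega\times\{0\})$. Lemma 2.1(b) for $W$ and Lemma 2.1(a) for $W-V_l$ give
$$\liminf_{\varepsilon\to0}\int_\Omega\frac{V_l(\lambda,\varepsilon)}{\log(1/\varepsilon)}\,d\lambda>0 .$$
Since $0\le V_l\le l\log(1+\|\xi\|^2/\varepsilon)$, dominated convergence shows that $\int_\Omega(\gamma_1+\dots+\gamma_l)\,d\lambda>0$.

So $\gamma_1>0$ on a subset of $\Omega$ of positive area. At almost every point of this subset $\gamma_j\to0$. At such a point there are $k$ and rationals $\alpha,\beta$ with $\gamma_k>\alpha>\beta>\gamma_{k+1}$, and the inequalities (3.5) hold from some $n_0$ on. There are only countably many quadruples $(k,\alpha,\beta,n_0)$, so one of them works on a set of positive area. ∎

## 4. Proof of Theorem E

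Fix the data of Proposition 3.2 and put $s=(\alpha-\beta)/2$. Throughout, $\lambda\in\Lambda$ and $n\ge n_0$. We write $A_n,F_n,G_n$ for the values at $\varepsilon=\varepsilon_n$. Constants $C$ do not depend on $\lambda$, $n$ or $x$.

**Step 1: the fibres.** Let $\Pi_n(\lambda)$ be the spectral projection of $G_n$ for its $k$ largest eigenvalues. By the gap in (3.5), it is well defined and norm continuous on $\Lambda$. Since $G_n\le G_{n+1}$, every $v\in\ker\Pi_{n+1}$ satisfies
$$e^{\alpha n}\|\Pi_nv\|^2\le\langle G_nv,v\rangle\le\langle G_{n+1}v,v\rangle\le e^{\beta(n+1)}\|v\|^2.$$
Both projections have rank $k$, so
$$\|\Pi_n-\Pi_{n+1}\|_{HS}^2=2\|\Pi_n(1-\Pi_{n+1})\|_{HS}^2\le Ce^{-2sn}.\tag{4.1}$$
Hence $\Pi_n(\lambda)$ converges to a projection $\Pi(\lambda)$ of rank $k$, and $\|\Pi-\Pi_n\|\le Ce^{-sn}$.

**Step 2: approximate evaluations.** For $x\in H$ put $\rho_n(\lambda)=\langle F_nx,x\rangle^{1/2}$. From $F^{-1}=tt^*+\xi^2+\varepsilon$ we get
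$$\|t^*F_nx\|^2+\|\xi F_nx\|^2+\varepsilon_n\|F_nx\|^2=\rho_n^2.\tag{4.2}$$
We have $\rho_n\le e^{n/2}\|x\|$. Lemmas 3.1(a) and 2.1(a) give $\int_\Lambda\rho_n^2\,d\lambda\le Cn\|x\|^2$. Therefore
$$\|\rho_n\|_{L^q(\Lambda)}\le Cn^{1/q}e^{(1/2-1/q)n}\|x\|\qquad(2\le q<\infty).\tag{4.3}$$

Define $X_n(\lambda)=\Pi_n\xi F_n\in B(H)$. By (3.3), $\xi F\xi=1-G^{-1}$. Applying (4.2) to $x=\xi v$ with $v\in\operatorname{ran}\Pi_n$, we find
$$\|t^*F_n\xi v\|^2+\varepsilon_n\|F_n\xi v\|^2=\langle(1-G_n^{-1})G_n^{-1}v,v\rangle\le e^{-\alpha n}\|v\|^2.$$
Taking adjoints gives
$$\|X_n(\lambda)t\|\le e^{-\alpha n/2},\qquad\varepsilon_n^{1/2}\|X_n(\lambda)\|\le e^{-\alpha n/2}.\tag{4.4}$$

**Step 3: convergence.** By the resolvent identity,
$$X_{n+1}x-X_nx=(\Pi_{n+1}-\Pi_n)\xi F_{n+1}x+(\varepsilon_n-\varepsilon_{n+1})X_nF_{n+1}x .$$
By (4.1), (4.2) and (4.4), this vector has norm at most $Ce^{-sn}\rho_{n+1}(\lambda)$.

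Fix $q>2$ with $1/2-1/q<s$. By (4.3), the maps $x\mapsto X_n(\cdot)x$ converge in operator norm to a bounded map $X:H\to L^q(\Lambda;H)$. Each of them is Hilbert–Schmidt into $L^2(\Lambda;H)$, because $X_n(\lambda)$ has rank at most $k$ and is bounded in $\lambda$. So $X$ is compact into $L^2(\Lambda;H)$.

Since $(1-\Pi)X_nx=(\Pi_n-\Pi)X_nx\to0$ in $L^2$, we have $(Xx)(\lambda)\in\operatorname{ran}\Pi(\lambda)$ a.e. Also $X_n\xi=\Pi_n(1-G_n^{-1})\to\Pi$ uniformly on $\Lambda$, so
$$(X\xi v)(\lambda)=\Pi(\lambda)v\qquad(v\in H).$$
Identify $\operatorname{ran}\Pi(\lambda)$ with $\mathbb C^k$ by a measurable orthonormal frame. Then (M1) holds, and (M2) holds with $x_j=\xi e_j$ for an orthonormal basis $(e_j)$ of $H$.

**Step 4: the commutant.** Let $S\in\{T\}'$, so that $St=tS$. By (4.4),
$$\|X_nS(th+\varepsilon_n^{1/2}h')\|\le e^{-\alpha n/2}\|S\|\,(\|h\|+\|h'\|)\qquad(h,h'\in H).\tag{4.5}$$
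Given $x$, put $v=(1-\Pi_n)\xi F_nx$. The identities $x=(tt^*+\varepsilon_n+\xi^2)F_nx$ and $\xi v=(tt^*+\varepsilon_n)A_n\xi v$ give
$$x-\xi X_nx=(tt^*+\varepsilon_n)(F_nx+A_n\xi v).\tag{4.6}$$
By (4.2), the vectors $t^*F_nx$, $\varepsilon_n^{1/2}F_nx$ and $v$ have norm at most $\rho_n$. Since $\Pi_nv=0$, we also have
$$\|t^*A_n\xi v\|^2+\varepsilon_n\|A_n\xi v\|^2=\langle\xi A_n\xi v,v\rangle\le e^{\beta n}\rho_n^2 .$$
Applying (4.5) to (4.6) therefore yields
$$\|X_nSx-(X_nS\xi)X_nx\|\le4\|S\|e^{-sn}\rho_n.\tag{4.7}$$

The right side tends to $0$ in $L^2(\Lambda)$. Since $S\xi$ is Hilbert–Schmidt, Step 3 shows that $\lambda\mapsto X_n(\lambda)S\xi$ converges in $L^2$, as a function with values in the Hilbert–Schmidt class. Call the limit $\Psi$. Passing to the limit in $L^1$ in (4.7) gives $XSx=\Psi\,Xx$ a.e. So (M3) holds with $\Phi_S(\lambda)$ the compression of $\Psi(\lambda)$ to $\operatorname{ran}\Pi(\lambda)$. ∎

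## 5. Proof of Theorem F

Bounded subsets of $B(H)$ are separable and metrizable in the strong operator topology. We may therefore replace $\mathcal A$ by a strongly dense unital subalgebra that is the linear span of a sequence $(S_j)$. This does not change the invariant subspaces. Among all models for this algebra, choose one with $k$ minimal.

By (M2), $\Phi_S$ is determined a.e. by $S$. So $S\mapsto\Phi_S$ is linear, multiplicative and unital, up to null sets. Restricting a model to a subset of positive area again gives a model.

All sets $E$ below are measurable subsets of $\Lambda$ of positive area. Define $J_E:H\to\mathbb C^k$ and $b(E)$ by
$$J_Ex=\frac1{|E|}\int_EXx\,d\lambda,\qquad b(E)=\sup_{\|x\|\le1}\Big(\frac1{|E|}\int_E|Xx|^2\,d\lambda\Big)^{1/2}.$$
Let $C_X$ be the norm of $X:H\to L^q$. By (M2) and Hölder's inequality,
$$\|J_E\|\le b(E),\qquad0<b(E)\le C_X|E|^{-1/q}.\tag{5.1}$$
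The symbols $X^*$ and $\|X\|$ refer to $X$ as an operator into $L^2$.

### 5.1. Good sets

**Lemma 5.1.** *There is $c_0\in(0,1]$, depending only on $k$ and $q$, such that every set $E_0$ contains a set $E$ with $\|J_E\|\ge c_0\,b(E)$.*

*Proof.* By (5.1), the supremum of $b(E)|E|^{1/q}$ over $E\subset E_0$ is positive and finite. Choose $E_1\subset E_0$ attaining at least half of it, and put $b_1=b(E_1)$. Then
$$b(E)\le2b_1(|E_1|/|E|)^{1/q}\qquad(E\subset E_1).\tag{5.2}$$
Choose a unit vector $x$ with $\int_{E_1}|Xx|^2\ge b_1^2|E_1|/2$, and let $E_2=\{\lambda\in E_1:|Xx|\ge b_1/2\}$. By (5.2),
$$\tfrac14b_1^2|E_1|\le\int_{E_2}|Xx|^2\,d\lambda\le4b_1^2|E_1|\,(|E_2|/|E_1|)^{1-2/q}.$$
As $q>2$, this gives $|E_2|\ge c|E_1|$ with $c=16^{-q/(q-2)}$.

At each point of $E_2$, one of the $2k$ real coordinates of $Xx$ has modulus at least $b_1/(2\sqrt{2k})$. So there is $E\subset E_2$ with $|E|\ge|E_2|/(4k)$ on which one fixed coordinate satisfies this bound and has constant sign. Then $|J_Ex|\ge b_1/(2\sqrt{2k})$, while $b(E)\le2b_1(4k/c)^{1/q}$ by (5.2). ∎

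**Lemma 5.2.** *After replacing $\Lambda$ by a subset of positive area, the following hold.*

(a) *Every $\Phi_S$, $S\in\mathcal A$, is essentially bounded.*

(b) *There is $L\ge1$ such that every set $E_0$ contains a set $E$ with*
$$\|J_E^*v\|\ge L^{-1}b(E)\,|v|\qquad(v\in\mathbb C^k).\tag{5.3}$$

*Proof.* For a.e. $\lambda$, the span $\mathcal A(\lambda)$ of the matrices $\Phi_{S_j}(\lambda)$ is a unital subalgebra of $M_k(\mathbb C)$. We claim that $\mathcal A(\lambda)=M_k(\mathbb C)$ on a set of positive area.

Suppose not. By Burnside's theorem, for a.e. $\lambda$ there is an orthogonal projection $P\ne0,1$ on $\mathbb C^k$ with
$$P\Phi_{S_j}(\lambda)=P\Phi_{S_j}(\lambda)P\quad\text{for all }j.$$
With Borel representatives of the $\Phi_{S_j}$, this is a Borel condition on $(\lambda,P)$. The von Neumann selection theorem gives a measurable choice $P(\lambda)$. Restrict to a set of positive area on which $P(\lambda)$ has constant rank, and choose a measurable orthonormal frame for its range. Then $PX$ is a model with smaller $k$, a contradiction.

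It follows that for some $k^2$ of the operators $S_j$, the matrices $\Phi_{S_j}(\lambda)$ form a basis of $M_k(\mathbb C)$ on a set of positive area. Choose a basis in the essential range of this tuple of matrix functions. Shrink $\Lambda$ so that the tuple stays sufficiently close to that basis. Taking linear combinations, we obtain $K\ge1$ such that for every $M\in M_k(\mathbb C)$ with $\|M\|\le1$ there is $S_M\in\mathcal A$ with
$$\|S_M\|\le K,\qquad\|\Phi_{S_M}(\lambda)-M\|\le c_0/2\quad\text{a.e. on }\Lambda.\tag{5.4}$$

(a) Let $S\in\mathcal A$ and $R>\|S\|$. Then $\sum_nR^{-n}\|XS^nx_j\|_{L^1}<\infty$, so $R^{-n}\Phi_S^nXx_j\to0$ a.e. for each $j$. By (M2), the spectral radius of $\Phi_S(\lambda)$ is at most $\|S\|$ a.e. Hence $|\operatorname{tr}\Phi_S|\le k\|S\|$ a.e.

Apply this bound to $SS_M$ and use (5.4). With $\|\cdot\|_{\rm tr}$ the trace norm,
$$|\operatorname{tr}(\Phi_S(\lambda)M)|\le kK\|S\|+\tfrac12\|\Phi_S(\lambda)\|_{\rm tr}\quad\text{a.e.}$$
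Taking the supremum over a countable dense set of contractions $M$ gives $\|\Phi_S(\lambda)\|_{\rm tr}\le2kK\|S\|$ a.e.

(b) By Lemma 5.1 there are $E\subset E_0$ and a unit vector $x$ with $|J_Ex|\ge c_0b(E)$. Given a unit vector $v\in\mathbb C^k$, choose a contraction $M$ with $MJ_Ex=|J_Ex|v$. By (5.4),
$$K\|J_E^*v\|\ge|\langle J_ES_Mx,v\rangle|\ge|J_Ex|-\tfrac{c_0}2b(E)\ge\tfrac{c_0}2b(E).$$
So $L=2K/c_0$ works. ∎

Fix this $\Lambda$ and $L$, and call a set *good* if it satisfies (5.3). A maximal disjoint family of good subsets of $E_0$ is countable and covers $E_0$ up to a null set. Thus every set has a countable partition into good sets, up to a null set.

### 5.2. Bounded point evaluations

Let $(e_j)$ be an orthonormal basis of $H$. Suppose first that $\sum_j|(Xe_j)(\lambda)|^2<\infty$ on a set of positive area. On that set, $e_j\mapsto(Xe_j)(\lambda)$ defines a bounded operator $X_\lambda:H\to\mathbb C^k$, and for each $x$ we have $(Xx)(\lambda)=X_\lambda x$ a.e. For almost every such $\lambda$, the map $X_\lambda$ is onto and $X_\lambda S_j=\Phi_{S_j}(\lambda)X_\lambda$ for all $j$. Its kernel is then an invariant subspace of codimension $k$, and Theorem F holds.

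We may therefore assume that $\sum_j|(Xe_j)(\lambda)|^2=\infty$ a.e. Consider the countable family of normalized finite combinations of the $e_j$ with coefficients in $\mathbb Q+i\mathbb Q$. The supremum of $|Xf|$ over $f$ in this family is infinite a.e. So, for any $N$, we can split $\Lambda$ up to a null set into countably many pieces, on each of which $|Xf|\ge N$ for a single unit vector $f$. Every subset $E$ of such a piece has $b(E)\ge N$. Together with §5.1, this gives:

**(P)** *For every $N$, every set has a countable partition, up to a null set, into good sets $E$ with $b(E)\ge N$.*

### 5.3. The correction step

For $x\in H$ and $g\in L^2(\Lambda;\mathbb C^k)$ put
$$I(x,g)=\int_\Lambda|Xx|\,|g|\,d\lambda,\qquad\text{and let }\theta=L^{-2}.$$

**Lemma 5.3.** *If $I(x,g)<\delta$, then there are $x'\in H$ and $g'\in L^2(\Lambda;\mathbb C^k)$ with*
$$I(x',g')<(1-\theta/8)\,\delta,\qquad\|x'-x\|\le5L\sqrt\delta,\qquad\|X^*g'-X^*g\|\le5L\sqrt\delta.$$

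*Proof.* We shall obtain the constant $\sqrt{24}$ in place of $5$, after changing $g$ by an arbitrarily small amount in $L^2$. This suffices. Since $I(x,\cdot)$ is continuous on $L^2$, we may assume that $g$ is simple and that $Xx$ is bounded on $\{g\neq0\}$. We may also assume $g\ne0$. Fix $\tau\in(0,1)$ with
$$I(x,g)+2\tau\|g\|_{L^1}<\delta,\qquad\tau\|g\|_{L^1}<\theta\delta/8,$$
and put $\Gamma=\|g\|_\infty\big(2+\sup_{\{g\ne0\}}|Xx|\big)$. Let $N$ be large; it will be chosen below.

*Cells.* By (P), partition $\{g\ne0\}$, up to a null set, into good sets $E_i$ such that:

- $b_i:=b(E_i)\ge N$;
- $g$ equals a constant $g_i\ne0$ on $E_i$;
- $|Xx-a_i|\le\tau$ on $E_i$ for some constant $a_i\in\mathbb C^k$.

Keep finitely many cells, enough that $\tilde g=\sum_ig_i1_{E_i}$ is as close to $g$ in $L^2$ as we wish. Put $r_i=|a_i|+\tau$. Then $\tau\le r_i\le|Xx|+2\tau$ on $E_i$, so
$$\sum_ir_i|g_i||E_i|<\delta,\qquad r_i|g_i|\le\Gamma.\tag{5.5}$$
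Define
$$p_i=b_i^2\,|E_i|\,|g_i|/r_i .$$
By (5.1), $b_i^2|E_i|\le C_X^qb_i^{2-q}\le C_X^qN^{2-q}$. Hence $0<p_i\le1/2$ for all $i$ when $N$ is large.

*Correctors.* Write $J_i=J_{E_i}$, and put $v_i=(J_iJ_i^*)^{-1}a_i$ and $u_i=J_i^*v_i$. By (5.3),
$$J_iu_i=a_i,\qquad\|u_i\|\le L|a_i|/b_i,\qquad|v_i|\le L^2|a_i|/b_i^2.\tag{5.6}$$
So on $E_i$ the function $Xu_i$ has mean $a_i$ and mean square at most $L^2|a_i|^2$. The mean of $|a_i-\theta Xu_i|^2$ over $E_i$ is therefore at most
$$(1-2\theta+\theta^2L^2)|a_i|^2=(1-\theta)|a_i|^2.$$
By the Cauchy–Schwarz inequality,
$$\int_{E_i}|a_i-\theta Xu_i|\,d\lambda\le(1-\theta/2)\,r_i|E_i|.\tag{5.7}$$

*Interaction between cells.* From (5.5) and (5.6) we get
$$\sum_ip_i\|u_i\|^2\le L^2\delta.\tag{5.8}$$
For any $e\in H$ we have $\langle u_i,e\rangle=\langle v_i,J_ie\rangle$, and so
$$\sum_ip_i|\langle u_i,e\rangle|^2\le L^4\sum_i\frac{r_i|g_i|}{b_i^2}\,|E_i|\,|J_ie|^2\le\frac{L^4\Gamma}{N^2}\|Xe\|_{L^2}^2.\tag{5.9}$$
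Let $\eta>0$. By (M1) there is an orthogonal projection $P$ of finite rank with $\|X(1-P)\|\le\eta$. Use (5.8), and apply (5.9) to an orthonormal basis of $\operatorname{ran}P$. This gives
$$\sum_ip_i\|Xu_i\|_{L^2}^2\le2\eta^2L^2\delta+\frac{2L^4\Gamma\,\|X\|^4\operatorname{rank}P}{N^2}.$$
Choose first $\eta$ small and then $N$ large. Then the function $h=\big(2\sum_ip_i|Xu_i|^2\big)^{1/2}$ satisfies
$$\|g\|_{L^2}\|h\|_{L^2}<\theta\delta/8.\tag{5.10}$$

*Random selection.* Let $\chi_i$ be independent $\{0,1\}$-valued random variables with $\mathbb E\chi_i=p_i$. Put $\omega_i=(\chi_i-p_i)/(1-p_i)$. Then $\mathbb E\omega_i=0$ and $\mathbb E\omega_i^2\le2p_i$, and $\omega_i=1$ when $\chi_i=1$. Define
$$x'=x-\theta\sum_i\omega_iu_i,\qquad g'=\sum_i\frac{\chi_i}{p_i}\,g_i1_{E_i}.$$
By independence and (5.8),
$$\mathbb E\|x'-x\|^2\le2\theta^2L^2\delta\le2\delta.$$
Since $\|X^*(g_i1_{E_i})\|\le b_i|g_i||E_i|$, independence and (5.5) also give
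$$\mathbb E\|X^*(g'-\tilde g)\|^2\le\sum_i\frac{b_i^2|g_i|^2|E_i|^2}{p_i}=\sum_ir_i|g_i||E_i|<\delta .$$

When $\chi_i=1$ we have
$$Xx'=(Xx-a_i)+(a_i-\theta Xu_i)-\theta\sum_{j\ne i}\omega_jXu_j.$$
The last sum is independent of $\chi_i$, and its expected modulus at $\lambda$ is at most $h(\lambda)$. Using (5.5), (5.7) and (5.10), we obtain
$$\begin{aligned}
\mathbb E\,I(x',g')&\le\sum_i|g_i|\int_{E_i}\big(\tau+|a_i-\theta Xu_i|+h\big)\,d\lambda\\
&<\frac{\theta\delta}8+\Big(1-\frac\theta2\Big)\delta+\frac{\theta\delta}8=\Big(1-\frac\theta4\Big)\delta .
\end{aligned}$$
Consequently the random variable
$$I(x',g')+\frac\theta{24}\Big(\|x'-x\|^2+\|X^*(g'-\tilde g)\|^2\Big)$$
has expectation less than $(1-\theta/8)\delta$. Take an outcome at which it is less than $(1-\theta/8)\delta$. Then $I(x',g')<(1-\theta/8)\delta$, and both squared norms are at most $24L^2\delta$. ∎

### 5.4. Iteration

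Fix a unit vector $x^{(0)}$ and a set of positive area on which $|Xx^{(0)}|\le R$ for some finite $R$. By (P), for any $N$ this set contains a good set $E$ with $b(E)\ge N$. Take a unit vector $v\in\mathbb C^k$ and put
$$g^{(0)}=\frac{v\,1_E}{|E|\,\|J_E^*v\|}.$$
Then $\|X^*g^{(0)}\|=1$, and $I(x^{(0)},g^{(0)})\le RL/N$ by (5.3).

Put $\delta_n=(1-\theta/8)^n\delta_0$, with $\delta_0>0$ so small that $5L\sum_{n\ge0}\sqrt{\delta_n}\le1/2$. Choose $N$ with $RL/N<\delta_0$. Repeated use of Lemma 5.3 gives $x^{(n)}$ and $g^{(n)}$ with $I(x^{(n)},g^{(n)})<\delta_n$ and
$$\|x^{(n+1)}-x^{(n)}\|\le5L\sqrt{\delta_n},\qquad\|X^*g^{(n+1)}-X^*g^{(n)}\|\le5L\sqrt{\delta_n}.$$
So $x^{(n)}\to x$ and $X^*g^{(n)}\to y$ in norm, where $\|x\|\ge1/2$ and $\|y\|\ge1/2$.

For $S\in\mathcal A$, Lemma 5.2(a) gives
$$|\langle Sx^{(n)},X^*g^{(n)}\rangle|=\Big|\int_\Lambda\langle\Phi_SXx^{(n)},g^{(n)}\rangle\,d\lambda\Big|\le\|\Phi_S\|_\infty\,\delta_n\longrightarrow0 .$$
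Thus $\langle Sx,y\rangle=0$. The closure of $\mathcal Ax$ is invariant under $\mathcal A$, contains $x\ne0$, and is orthogonal to $y\ne0$. This proves Theorem F. ∎

## 6. Proofs of the main results

**Proof of Theorem B.** For polynomials $p_1,p_2$, the commutator $[p_2(T)^*,p_1(T)]$ is of trace class by the Leibniz rule. Its trace is a sesquilinear form in $(p_1,p_2)$, which is nonzero by hypothesis. By polarization there is a polynomial $p$ such that $T_1=p(T)$ satisfies $\operatorname{tr}[T_1^*,T_1]\ne0$.

If this trace is positive, Theorems E and F give a nontrivial hyperinvariant subspace for $T_1$. If it is negative, apply them to $T_1^*$ and take the orthogonal complement. Since $\{T\}'\subset\{T_1\}'$, the subspace is hyperinvariant for $T$. ∎

**Proof of Theorem C.** Passing to $T^*$ if necessary, assume $\operatorname{tr}D_-<\operatorname{tr}D_+$. Suppose that $T$ has no nontrivial rationally invariant subspace, and fix $e\neq0$. Then the vectors $r(T)e$ are dense in $H$. We show that $D$ is of trace class, following Voiculescu's argument for the Berger–Shaw theorem [20].

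Any finitely many vectors $r(T)e$ lie in a space of the form $\operatorname{span}\{f,Tf,\dots,T^lf\}$. Indeed, take $f=d(T)^{-1}e$, where $d$ is a common denominator without zeros on $\sigma(T)$. Hence there are finite-rank orthogonal projections $P_n\to1$ strongly with $\operatorname{rank}\big((1-P_n)TP_n\big)\le1$. For these,
$$\operatorname{tr}(P_nDP_n)=\|(1-P_n)TP_n\|_{HS}^2-\|(1-P_n)T^*P_n\|_{HS}^2\le\|T\|^2.$$
So $\operatorname{tr}(P_nD_+P_n)\le\|T\|^2+\operatorname{tr}D_-$, and Fatou's lemma gives $\operatorname{tr}D_+<\infty$.

Thus $D$ is of trace class and has positive trace. Theorem B gives a nontrivial hyperinvariant subspace. Such a subspace is rationally invariant, which is a contradiction. ∎

**Proof of Theorem A.** In finite dimensions, take the span of an eigenvector. In a nonseparable space, take the closure of the set of vectors $r(T)e$ for any $e\neq0$. Otherwise the space is $H$.

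If $T$ is normal, take the range of a nontrivial spectral projection, or any nontrivial subspace if $T$ is scalar. If $T$ is hyponormal and not normal, then $\operatorname{tr}D_-=0<\operatorname{tr}D_+$, and Theorem C applies. ∎

**Proof of Corollary D.** (1) If $S$ is normal, this is contained in [11, Theorem 1.1], which states that every trace-class perturbation of a subnormal operator on $H$ has a nontrivial invariant subspace.

Suppose that $S$ is not normal, and put $T=S+K$. Then $D=[S^*,S]+C$, where
$$C=[S^*,K]+[K^*,S]+[K^*,K]$$
is of trace class and has trace zero. Since $D\ge C$, compressing to the negative spectral subspace of $D$ shows that $\operatorname{tr}D_-<\infty$. If $[S^*,S]$ is of trace class, then $\operatorname{tr}D=\operatorname{tr}[S^*,S]>0$. Otherwise $\operatorname{tr}D_+=\infty$. In both cases Theorem C applies.

(2) Suppose that $T$ has no nontrivial invariant subspace. Then $T$ is injective with dense range, so $T=U|T|$ with $U$ unitary. The operators $R_1=U|T|^{1/2}$ and $R_2=|T|^{1/2}$ are injective with dense range, and $T=R_1R_2$.

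If $M$ were a nontrivial invariant subspace of the Aluthge transform $\tilde T=R_2R_1$, then $\overline{R_1M}$ would be a nonzero invariant subspace of $T$. It would be proper, because $R_2$ has dense range and maps it into $M$. So $\tilde T$ has no nontrivial invariant subspace, and by the same argument neither does its own Aluthge transform.

By Aluthge's theorem [1], the second Aluthge transform of a $p$-hyponormal operator is hyponormal. This contradicts Theorem A. ∎
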